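\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Hil}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\Past}{\mathcal P}
\newcommand{\Fut}{\mathcal U}
\newcommand{\Stop}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Derivations and Kato's problem]{Derivations and Kato's square root problem on fractals and Dirichlet spaces}
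\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study operators $L=\partial^*A\partial$, where $\partial$ is the derivation of a strongly local Dirichlet form $\E$ and $A$ is a complex, bounded, measurable, elliptic coefficient. We prove Kato's square root estimate $\|\sqrt L\,u\|^2\asymp\E(u)$ on every space with two-sided Gaussian heat kernel bounds, and on uniformly finitely ramified fractals with sub-Gaussian bounds. In particular it holds on all p.c.f.\ self-similar sets with regular harmonic structure, on Laakso spaces, and on all complete manifolds with volume doubling and the Poincar\'e inequality. Dirichlet conditions may be imposed on an arbitrary closed set. The proof rests on an inequality for quadratic forms on a tree, which also extends the piecewise harmonic decomposition of Ionescu, Rogers and Teplyaev to non-symmetric forms.
\tableofcontents
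\end{abstract}

\subjclass[2020]{28A80, 31C25, 47B44, 42B37, 46E36, 46L87}
\keywords{Derivation, Dirichlet form, Kato square root problem, finitely ramified fractal, Poincar\'e inequality.}
\maketitle

\section{Introduction}

On $\mathbb R^n$ the gradient and the square root of the Laplacian have the same $L^2$ norm. Kato's square root problem, which goes back to~\cite{Ka61}, asked whether the two norms remain comparable when the Laplacian is replaced by $L=-\operatorname{div}A\nabla$, with $A$ a bounded measurable complex elliptic matrix. The answer is immediate if $A$ is Hermitian, but the abstract statement for sectorial forms is false~\cite{Mc}. The problem was solved on the line by Coifman, McIntosh and Meyer~\cite{CMM}, together with the boundedness of the Cauchy integral on Lipschitz curves, and in all dimensions by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian~\cite{AHLMT}.

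Every strongly local regular Dirichlet form has a gradient, namely the derivation $\partial$ of Cipriani and Sauvageot~\cite{CS03}, with values in a Hilbert module $\Hil$. Its Fredholm module on fractals was introduced in~\cite{CS09}. Ionescu, Rogers and Teplyaev~\cite{IRT} described $\Hil$ on finitely ramified sets by piecewise harmonic functions, as part of a program to build vector analysis and differential geometry on fractals; see also~\cite{HRT,HT}. In this calculus a measurable coefficient is an operator $A$ on $\Hil$ that commutes with the module action, and so Kato's problem makes sense for $L=\partial^*A\partial$. It bears on the symmetric theory too, because a positive answer shows that the phase of the Dirac operator is stable under bounded measurable changes of the Riemannian structure.

The Euclidean theorem has been extended to manifolds with Ricci curvature and injectivity radius bounds~\cite{AKM,BM,AMR}, to subelliptic operators on Lie groups~\cite{BEM}, to $A_2$ weights~\cite{CUR}, and to domains whose Dirichlet boundary is Ahlfors regular~\cite{BEH}. These proofs replace $\nabla u$ by its averages over cubes, which requires a way of comparing gradients at different points. The module $\Hil$ provides none. On the Sierpi\'nski gasket $\partial u$ does not even live on the same set as the volume, since energy measures are singular~\cite{Ku}. We know of no earlier solution on such a fractal, nor of one that assumes only doubling and the Poincar\'e inequality, even for smooth manifolds.

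In this paper we solve Kato's problem in both settings (Theorem~\ref{thm-main}). No curvature, group structure or coordinates are used, and Dirichlet conditions are allowed on any closed set. Thus the result also covers the Dirichlet problem on an arbitrary open subset of $\mathbb R^n$. We deduce that the square root and the phase of the Dirac operator are Lipschitz functions of $A$ (Corollary~\ref{cor-Lip}). We also show that the orthogonal decomposition of~\cite{IRT} survives as a Riesz decomposition when the form is not symmetric (Theorem~\ref{thm-Riesz}).

There are two main steps. The first is an inequality for quadratic forms on a tree (Theorem~\ref{thm-tree}), which does the work of both the $T(b)$ argument and the Carleson embedding in the Euclidean proof. It was suggested by the matrix weighted embedding theorem of Culiuc and Treil~\cite{CT} and by Glover's bound for a linear system in terms of its Hankel singular values~\cite{Gl}. The second is an approximation of finite energy functions by spaces of bounded dimension, with square summable errors (Proposition~\ref{prop-FD}). On $\mathbb R^n$ this is Dorronsoro's theorem~\cite{Do}, and the spaces consist of affine functions. In the Gaussian case we obtain them from the theorem of Keith and Zhong~\cite{KZ} and a determinant argument in the spirit of~\cite{CM,Kl}. Decompositions adapted to an accretive coefficient go back at least to~\cite{CJS}, and the problem of partitioning functions in the domain of a fractal Laplacian was treated in~\cite{RST}.

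We do not obtain the theorem for the Sierpi\'nski carpet. Remark~\ref{rem-carpet} identifies the one estimate that is missing there.

\section{Background}

\subsection*{Dirichlet forms and derivations}
Let $(X,d)$ be a connected metric space with more than one point, in which closed balls are compact. Let $\mu$ be a Radon measure of full support, and $(\E,\F)$ a strongly local regular Dirichlet form on $L^2(\mu)$, see~\cite{FOT}. Functions are complex valued, and elements of $\F$ are taken quasi-continuous. We write $\|f\|_E$ for the norm in $L^2(E,\mu)$, $f_E$ for the mean over $E$, and $tB$ for the ball concentric with $B$ and of $t$ times the radius. The energy measure of $u$ is $\nu_u$, normalized by $\nu_u(X)=\E(u)$.

Bounded Borel functions act on the Hilbert module $\Hil$, and the derivation $\partial:\F\to\Hil$ satisfies
\[
 \|b\,\partial u\|_\Hil^2=\int|b|^2\,d\nu_u,\qquad
 \partial(uv)=u\,\partial v+v\,\partial u\quad(u,v\text{ bounded}),
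\]
see~\cite{CS03,IRT,HRT}. The measure $\nu_u$ vanishes on open sets where $u$ is constant. The generator of $\E$ is $\Delta=-\partial^*\partial$.

\subsection*{Elliptic operators}
\begin{definition}
Let $0<\lambda\le1$. An operator $A$ on $\Hil$ is \emph{$\lambda$-elliptic} if it commutes with the action of bounded Borel functions, $\|A\|\le\lambda^{-1}$, and $\re\langle A\xi,\xi\rangle\ge\lambda\|\xi\|^2$ for all $\xi\in\Hil$.
\end{definition}

Fix a closed set $X_0\subset X$, possibly empty, and let $\F_0$ consist of the $u\in\F$ that vanish quasi-everywhere on $X_0$. The form $\E_A(u,v)=\langle A\partial u,\partial v\rangle$ is closed and sectorial on $\F_0$. Let $L=L_A$ be the associated maximal accretive operator on $L^2(X\setminus X_0)$, whose elements we extend by zero, and let $\sqrt L$ be its accretive square root~\cite{Ka}. We have $L_A^*=L_{A^*}$, and $Lw$ vanishes on any open set where $w$ does.

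\subsection*{The geometric mean of two forms}
On a finite dimensional space, ``form'' will mean a non-negative Hermitian form. We write $W(x)=W(x,x)$. The geometric mean of Pusz and Woronowicz~\cite{PW} is the form
\begin{equation}\label{eq-mean}
 (W\#M)(x)=\frac2\pi\int_0^\infty\min_y\bigl(W(x-y)+s^2M(y)\bigr)\frac{ds}{s^2}.
\end{equation}
The formula shows that $W\#M$ increases with $W$ and $M$, and is superadditive in the pair $(W,M)$. On a subspace it is at most the mean of the restricted forms.

If $M\le W$, we may factor out the null space of $W$ and use $W$ as the inner product. Then $M(x)=W(\sigma x)$ for an operator $0\le\sigma\le1$, and diagonalizing $\sigma$ gives $(W\#M)(x)=W(\sigma x,x)$. The eigenvalues of $\sigma$ in decreasing order are denoted $\sigma_j(W,M)$. Thus $\sigma_j(W,M)\le t$ if and only if $M\le t^2W$ on a subspace of codimension less than $j$.

\section{The square root estimate and the Dirac operator}

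\subsection*{Assumptions and sufficient conditions}
We assume that there are $\beta\ge2$ and $C,\kappa\ge1$ for which the following hold.
\begin{enumerate}
\item[A1] (Doubling.) $\mu(2B)\le C\mu(B)$ for all balls $B$.
\smallskip
\item[A2] (Poincar\'e inequality.) $\|u-u_B\|_B^2\le Cr^\beta\nu_u(\kappa B)$ for $u\in\F$ and all balls $B$ of radius $r$.
\smallskip
\item[A3] (Cutoff inequality.) For $x\in X$ and $R,r>0$ there is $\chi\in\F$, with $0\le\chi\le1$, equal to $1$ on $B(x,R)$ and supported in $B(x,R+r)$, such that, with $\Omega=B(x,R+r)\setminus B(x,R)$,
\[
 \int|u|^2\,d\nu_\chi\le C\nu_u(\Omega)+Cr^{-\beta}\|u\|_\Omega^2\qquad(u\in\F).
\]
\item[A4] One of the following holds.
\begin{enumerate}
\item[(G)] $\beta=2$, and every compactly supported Lipschitz function $u$ belongs to $\F$ and satisfies $\nu_u\le C(\Lip u)^2\mu$. Here $\Lip u$ is the pointwise Lipschitz constant.
\item[(FR)] $\F\subset C(X)$, and for every ball $B$ there is an open set $U$, with at most $C$ boundary points, such that $B\subset U\subset\kappa B$.
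\end{enumerate}
\end{enumerate}

Conditions A1--A3 are the usual analytic form of two-sided sub-Gaussian heat kernel estimates with walk dimension $\beta$, see~\cite{GHL}. Under (G), condition A3 is automatic because Lipschitz cutoffs may be used. If $d$ is the intrinsic metric of $\E$, then A1 and A2 with $\beta=2$ are equivalent to two-sided Gaussian bounds~\cite{St}, and they imply (G)~\cite{KoZ}.

From now on $C$ denotes a constant depending only on $\lambda$ and the constants in A1--A4.

\begin{theorem}\label{thm-main}
Assume A1--A4. For every closed set $X_0$ and every $\lambda$-elliptic $A$ we have $\dom\sqrt{L_A}=\F_0$ and
\[
 C^{-1}\E(u)\le\bigl\|\sqrt{L_A}\,u\bigr\|^2\le C\,\E(u)\qquad(u\in\F_0).
\]
\end{theorem}

\subsection*{Reduction to almost orthogonality}
For $w\in\dom L$ and $r>0$ put
\[
 [w]_r^2=r^{-\beta}\|w\|^2+r^\beta\|Lw\|^2.
\]
Ellipticity gives $\E(w)\le\lambda^{-1}[w]_r^2$. The substance of the theorem is that this bound can be summed over scales.

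\begin{proposition}\label{prop-Bessel}
For every finitely supported sequence $(w_n)_{n\in\mathbb Z}$ in $\dom L$,
\[
 \E\Bigl(\sum_nw_n\Bigr)\le C\sum_n[w_n]_{2^{-n}}^2.
\]
\end{proposition}

The proof occupies Sections~\ref{sec-tree} and~\ref{sec-local}. For $L=-\Delta$ it is immediate from Schur's test, since
\begin{equation}\label{eq-sym}
 |\E(w,w')|\le\|\Delta w\|\|w'\|\le(r'/r)^{\beta/2}[w]_r[w']_{r'}
\end{equation}
and $\E$ is symmetric. For general $A$ this argument controls only one triangular half of the matrix $\E_A(w_n,w_m)$.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
This deduction is standard. Let $s_n=2^{-n\beta}$, $R_n=(1+s_nL)^{-1}$ and $\psi(z)=\sqrt z/(1+z)$. For $u\in\dom\sqrt L$ set
\[
 w_n=(R_{n+1}-R_n)u=(s_n-s_{n+1})R_{n+1}LR_nu.
\]
Then $[w_n]_{2^{-n}}\le Cs_n^{1/2}\|LR_nu\|=C\|\psi(s_nL)\sqrt Lu\|$. The function $\sum_n|\psi(s_nz)|$ is bounded on the right half plane. Von Neumann's inequality for maximal accretive operators~\cite[Chapter 7]{Ha} therefore bounds all finite sums $\sum\pm\psi(s_nL)$ uniformly, and averaging over the signs gives $\sum_n[w_n]_{2^{-n}}^2\le C\|\sqrt Lu\|^2$.

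By Proposition~\ref{prop-Bessel}, $\E(R_nu-R_{-n}u)\le C\|\sqrt Lu\|^2$. As $n\to\infty$ we have $R_nu\to u$ in $L^2$ and $\E(R_{-n}u)\le Cs_{-n}^{-1}\|u\|^2\to0$. Hence $u\in\F_0$ and $\E(u)\le C\|\sqrt Lu\|^2$.

The same holds for $L^*$. So for $u\in\dom L$ and $v\in\dom\sqrt{L^*}$,
\[
 |\langle\sqrt Lu,\sqrt{L^*}v\rangle|=|\E_A(u,v)|\le C\E(u)^{1/2}\|\sqrt{L^*}v\|.
\]
The ranges of $\sqrt L$ and $\sqrt{L^*}$ have the same closure, because $\ker L=\ker L^*$. Thus $\|\sqrt Lu\|^2\le C\E(u)$ on $\dom L$. Since $\dom L$ is dense in $\F_0$ and $\sqrt L$ is closed, the theorem follows.
\end{proof}

\subsection*{Dependence on the coefficient}
If $A$ is self-adjoint, it represents a change of Riemannian structure, with new derivation $A^{1/2}\partial:\F_0\to\Hil$. Let $U_A$ be the partial isometry in the polar decomposition $A^{1/2}\partial=U_A\sqrt{L_A}$. The phase of the corresponding Dirac operator is $\left(\begin{smallmatrix}0&U_A^*\\U_A&0\end{smallmatrix}\right)$. When $A=I$ and $X_0=\emptyset$, the operator $2U_AU_A^*-I$ is the symmetry $F$ of the Fredholm module in~\cite{CS09,IRT}.

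\begin{corollary}\label{cor-Lip}
If $A$ and $A'$ are $\lambda$-elliptic, then
\[
 \bigl\|\sqrt{L_A}u-\sqrt{L_{A'}}u\bigr\|\le C\|A-A'\|\,\E(u)^{1/2}\qquad(u\in\F_0).
\]
If both are self-adjoint, then $\|U_A-U_{A'}\|\le C\|A-A'\|$.
\end{corollary}

\begin{proof}
For the first claim we may assume $0<\|A-A'\|<\lambda/4$. For $|z|<\lambda/2$ the coefficient $A+z(A'-A)/\|A'-A\|$ is $\lambda/2$-elliptic; call its operator $L_z$. The functions
\[
 z\mapsto\frac2\pi\int_\eps^\infty L_z(1+t^2L_z)^{-1}u\,dt
\]
are holomorphic. By the functional calculus they are bounded by $C\|\sqrt{L_z}u\|\le C\E(u)^{1/2}$ and tend to $\sqrt{L_z}u$ as $\eps\to0$. The limit is therefore holomorphic and bounded, and Cauchy's estimate applies.

For the second claim, note that $U_A$ and $U_{A'}$ both vanish on $\ker L_A=\ker L_{A'}$, that $\|A^{1/2}-A'^{1/2}\|\le C\|A-A'\|$, and that
\[
 (U_A-U_{A'})\sqrt{L_A}u=(A^{1/2}-A'^{1/2})\partial u+U_{A'}\bigl(\sqrt{L_{A'}}-\sqrt{L_A}\bigr)u.\qedhere
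\]
\end{proof}

\section{Examples}

\subsection*{Finitely ramified fractals}
Let $X$ be a connected p.c.f.\ self-similar set with a regular harmonic structure and resistance weights $r_j$. Give it the resistance metric and the self-similar measure with weights $r_j^S$, where $\sum r_j^S=1$. Then A1--A3 and (FR) hold with $\beta=S+1$.

Indeed, a ball of radius $r$ lies in a connected union of boundedly many cells of resistance size comparable to $r$, see~\cite[Section 4.2]{Ki}. On each such cell $K$ we have $\mu(K)\asymp r^S$ and $(\operatorname{Osc}_Ku)^2\le Cr\nu_u(K)$. This gives A1, A2 and (FR). It gives A3 when $\chi$ is piecewise harmonic on cells whose size is a small multiple of $r$. The Sierpi\'nski gasket and all nested fractals are included.

\subsection*{Infinitely ramified fractals and other Gaussian spaces}
Every complete doubling metric measure space with a $(1,2)$-Poincar\'e inequality carries a Dirichlet form satisfying A1--A3 and (G). It is obtained by choosing a measurable inner product on Cheeger's cotangent bundle~\cite{Ch}. Among these spaces are the Laakso spaces~\cite{La} and the self-similar spaces of Kleiner and Schioppa~\cite{KS}.

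Theorem~\ref{thm-main} also applies to complete manifolds with the parabolic Harnack inequality, and so to all those of non-negative Ricci curvature, with no condition on the injectivity radius. Further examples are $\mathrm{RCD}(0,N)$ spaces and $\mathbb R^n$ with any $2$-admissible weight. Taking $X=\mathbb R^n$ and varying $X_0$ gives the Dirichlet problem on every open set. Taking for $X$ the completion of an inner uniform domain~\cite{GSC} gives mixed boundary conditions with an arbitrary closed Dirichlet part.

\section{Quadratic forms on a tree and piecewise harmonic functions}\label{sec-tree}

\subsection*{An inequality on trees}
Let $\T$ be a finite rooted tree. Since its vertices will be cells, we write $R\subseteq Q$ if $R$ equals $Q$ or descends from it, and $R\subsetneq Q$ if in addition $R\ne Q$ as vertices. Let $e_Q$ be the standard basis of $\mathbb C^\T$ and $|c|$ the Euclidean norm. The \emph{past} and the \emph{future} of $Q$ are
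\[
 \Past_Q=\operatorname{span}\{e_R:R\supsetneq Q\},\qquad
 \Fut_Q=\operatorname{span}\{e_R:R\subseteq Q\}.
\]
Suppose that for each $Q$ we are given a form $q_Q$ on $\mathbb C^\T$ which depends only on the coordinates $c_R$ with $R\supseteq Q$. Put
\[
 N_Q(c)=\sum_{R\subseteq Q}\bigl(|c_R|^2+q_R(c)\bigr),
\]
and define forms on $\Past_Q$ by
\[
 W_Q(x)=N_Q(x),\qquad K_Q(x)=\min_{f\in\Fut_Q}N_Q(x+f),\qquad M_Q=W_Q-K_Q.
\]
The numbers $\sigma_j(W_Q,M_Q)$ are the cosines of the principal angles between the past and the future, measured by $N_Q$.

\begin{theorem}\label{thm-tree}
Suppose there is $D\ge1$ such that for every $Q\in\T$
\[
 \text{\rm(i)}\ N_Q(e_Q)\le D,\qquad
 \text{\rm(ii)}\ W_Q\le DK_Q,\qquad
 \text{\rm(iii)}\ \sum_j\sigma_j(W_Q,M_Q)\le D.
\]
Then $\sum_Qq_Q(c)\le C_D|c|^2$ for all $c$, where $C_D$ depends only on $D$.
\end{theorem}

We first measure what a rank one perturbation does to the geometric mean.

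\begin{lemma}\label{lem-gain}
Let $W,M,M'$ be forms with $M\le W$ and $\sigma_1(W,M)<1$. Put $K=W-M$, $S=W+W\#M$ and
\[
 \Theta=\prod_j\frac{1+\sigma_j(W,M)}{1-\sigma_j(W,M)}.
\]
If $M'\le M-\eps|K(\cdot,e)|^2$ for some vector $e$ and some $\eps>0$, then
\[
 W\#M'\le W\#M-2\eps\Theta^{-2}|S(\cdot,e)|^2.
\]
\end{lemma}

\begin{proof}
Use $W$ as the inner product, and let $\sigma^2$ and $\sigma'^2$ represent $M$ and $M'$. Put $v=\sqrt\eps(1+\sigma)e$ and $k=(1-\sigma)v$. The hypothesis is $\sigma^2-\sigma'^2\ge kk^*$, and we must show that $Y=\sigma-\sigma'$ satisfies $Y\ge2\Theta^{-2}vv^*$. The operators $Y$, $kk^*$ and $vv^*$ vanish on $\ker\sigma$, so we may assume $\sigma$ is invertible. We may also assume $k\neq0$.

We have $\sigma Y+Y\sigma=\sigma^2-\sigma'^2+Y^2\ge kk^*$. Therefore
\[
 Y=\int_0^\infty e^{-t\sigma}(\sigma Y+Y\sigma)e^{-t\sigma}\,dt
 \ge Z:=\int_0^\infty e^{-t\sigma}kk^*e^{-t\sigma}\,dt.
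\]
The range of $Z$ is the smallest $\sigma$-invariant subspace containing $k$. It contains $v$, and we now work in it. From $\sigma Z+Z\sigma=kk^*$ we get
\[
 (1+\sigma)Z(1+\sigma)=(1-\sigma)(Z+2vv^*)(1-\sigma).
\]
Taking determinants gives $1+2v^*Z^{-1}v\le\Theta^2$. Hence $vv^*\le(v^*Z^{-1}v)Z\le\frac12\Theta^2Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tree}]
Let $S_Q=W_Q+W_Q\#M_Q$, regarded as a form on $\mathbb C^\T$ that ignores the coordinates outside $\Past_Q$. We claim that
\begin{equation}\label{eq-Bellman}
 q_Q(c)+\sum_{Q'}S_{Q'}(c)\le S_Q(c)+C_D|c_Q|^2,
\end{equation}
where $Q'$ runs over the children of $Q$. The theorem follows by summing over $Q$, because $S_Q=0$ at the root.

Write $e=e_Q$. On $\Past_Q\oplus\mathbb Ce$, which is the past of each child, consider
\[
 W=|c_Q|^2+q_Q+\sum_{Q'}W_{Q'},\qquad M'=\sum_{Q'}M_{Q'},\qquad K'=W-M'.
\]
Here $W$ is the restriction of $N_Q$. By (i) and (ii), $1\le K'(e)\le D$ and $W\le DK'$. The minimizations in the futures of distinct children are independent, so for $x\in\Past_Q$
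\[
 K_Q(x)=\min_{t\in\mathbb C}K'(x+te)=K'(x)-|K'(x,e)|^2/K'(e).
\]
Define $M=M'+\frac12|K'(\cdot,e)|^2/K'(e)$ and $K=W-M$. The last identity shows that $M\le M_Q$ on $\Past_Q$. The Cauchy--Schwarz inequality gives $K\ge\frac12K'\ge W/(2D)$. Consequently $\sigma_j=\sigma_j(W,M)$ satisfies
\[
 \sigma_{j+1}\le\sigma_j(W_Q,M_Q),\qquad 1-\sigma_j^2\ge1/(2D).
\]
By (iii), $\Theta\le\exp\sum_j4\sigma_j/(1-\sigma_j^2)\le\exp(8D(D+1))$.

Since $K(\cdot,e)=\frac12K'(\cdot,e)$, Lemma~\ref{lem-gain} applies with $\eps=2/D$. Let $\eps'=2\eps\Theta^{-2}$, $S=W+W\#M$ and $z=x+te$ with $x\in\Past_Q$. Superadditivity of the mean and the lemma give
\[
 q_Q(z)+\sum_{Q'}S_{Q'}(z)\le(W+W\#M')(z)\le S(z)-\eps'|S(z,e)|^2.
\]
Expanding $S(z-te)$ shows that $S(z)\le S(x)+2|t||S(z,e)|$, so the right side is at most $S(x)+|t|^2/\eps'$. Finally $S(x)\le S_Q(x)$ by~\eqref{eq-mean}, because $W=W_Q$ and $M\le M_Q$ on $\Past_Q$. This proves~\eqref{eq-Bellman}.
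\end{proof}

\subsection*{Finitely ramified sets with resistance form}
The simplest application needs no measure and none of A1--A4. It is not used later, but it is the model for the proof of Proposition~\ref{prop-Bessel}.

In this subsection $X$ has a finitely ramified cell structure and a resistance form as in~\cite[Section 5]{IRT}. The cells are $X_\alpha$, their finite boundaries are $V_\alpha$, and $V_n$ is the union of the boundaries of the $n$-cells. We use two facts from that setting. Energy measures have no atoms, and $\one_{X_\alpha}u\in\F$ whenever $u\in\F$ vanishes on $V_\alpha$.

For an $n$-cell $X_\alpha$, let $J_\alpha(A)$ consist of the $G\in\F$ that vanish on $V_n$ and outside $X_\alpha$, and satisfy $\E_A(G,v)=0$ for all $v\in\F$ vanishing on $V_{n+1}$. For $A=I$ these are the mutually orthogonal spaces $J_\alpha^D$ of~\cite{IRT}.

\begin{theorem}\label{thm-Riesz}
If $\#V_\alpha\le m$ for all $\alpha$ and $A$ is $\lambda$-elliptic, then $\E(\sum G_\alpha)\asymp\sum\E(G_\alpha)$ for all finite sums with $G_\alpha\in J_\alpha(A)$. The constants depend only on $m$ and $\lambda$.
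\end{theorem}

\begin{proof}
For the upper bound, normalize so that $\E(G_\alpha)\le1$ and put $u_c=\sum c_\alpha G_\alpha$. Let $\T$ be the tree of cells up to a sufficiently high level. Set $q_\alpha(c)=\nu_{u_c}(X_\alpha)$ at the leaves and $q_\alpha=0$ elsewhere. Condition (i) is clear.

If $x\in\Past_\alpha$ and $f\in\Fut_\alpha$, then $\E_A(u_x,u_f)=0$. So $\lambda\E(u_f)\le|\E_A(u_{x+f},u_f)|$, which gives $\E(u_f)\le\lambda^{-4}\nu_{u_{x+f}}(X_\alpha)$. Hence $N_\alpha(f)\le\lambda^{-4}N_\alpha(x+f)$, and (ii) follows from the triangle inequality. If $u_x$ vanishes on $V_\alpha$, then $\E_A(u_x,\one_{X_\alpha}u_x)=0$ and so $W_\alpha(x)=0$. Thus $W_\alpha$ has rank at most $m$, which gives (iii).

For the lower bound, the Lax--Milgram lemma provides $G'_\alpha\in J_\alpha(A^*)$ that agrees with $G_\alpha$ on $V_{n+1}$ and has $\E(G_\alpha')\le\lambda^{-4}\E(G_\alpha)$. Then $\E_A(\sum G_\alpha,\sum G'_\alpha)=\sum\E_A(G_\alpha,G_\alpha)$. Take real parts and apply the upper bound for $A^*$.
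\end{proof}

\section{Local structure of functions and proof of almost orthogonality}\label{sec-local}

We return to A1--A4. The results about $L$ in the first subsection apply in particular to $-\Delta$, which is the case $A=I$, $X_0=\emptyset$.

\subsection*{Local estimates}
For any $\eps>0$ the cutoff in A3 can be chosen so that
\[
 \int|u|^2d\nu_\chi\le\eps\nu_u(\Omega)+C_\eps r^{-\beta}\|u\|_\Omega^2.
\]
To see this, average the cutoffs of $k$ mutually separated subannuli of width $r/(2k)$; the first constant in A3 becomes $C/k^2$. By A3 and truncation, multiplication by $\chi$ preserves $\F$ and $\F_0$ and obeys the Leibniz rule. Let $\eta$ be $\chi$ or $1-\chi$, and let $y\in\dom L$. Expanding $\E_A(y,\eta^2y)$ and adjusting $\eps$, we obtain
\begin{equation}\label{eq-test}
 \frac\lambda2\int\eta^2\,d\nu_y\le\re\langle Ly,\eta^2y\rangle+\eps\nu_y(\Omega)+C_\eps r^{-\beta}\|y\|_\Omega^2.
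\end{equation}
Iterate this with $\eta=\chi$, with $\eps=\lambda2^{-\beta-2}$, and with the radii $R+(1-2^{-j})r$. The result is the Caccioppoli inequality
\begin{equation}\label{eq-Cac}
 \nu_y(B(x,R))\le Cr^{-\beta}\|y-a\|^2_{B(x,R+r)}+Cr^\beta\|Ly\|^2_{B(x,R+r)}.
\end{equation}
Here, and in the next lemma, $a=0$ in general. If $X_0=\emptyset$, then $a$ may be any constant, since we can test with $\chi^2(y-a)$.

\begin{lemma}\label{lem-compact}
For every ball $B$ of radius $R$ and every integer $j\ge1$ there is a family of at most $Cj$ balls with the following property. If $y\in\dom L$ has mean $a$ on each of them, then
\[
 \nu_y(B)\le Cj^{-4}R^{-\beta}\|y-a\|^2_{2B}+CR^\beta\|Ly\|_{2B}^2.
\]
\end{lemma}

\begin{proof}
By A1 there is $\theta>0$ such that, for $\rho\le R$, a $\rho$-separated subset of $2B$ has at most $C(R/\rho)^\theta$ points. Fix an integer $k\ge4\theta/\beta$ and let $\rho=Rj^{-1/\theta}/(8k\kappa)$. Take the balls of radius $\rho$ around a maximal $\rho$-separated subset of $2B$. Their $\kappa$-dilates have bounded overlap.

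Put $B_t=(1+\frac t{2k})B$. For $0\le i<k$, condition A2 gives $\|y-a\|^2_{B_{i+1/2}}\le C\rho^\beta\nu_y(B_{i+1})$. So by~\eqref{eq-Cac},
\[
 \nu_y(B_i)\le Cj^{-\beta/\theta}\nu_y(B_{i+1})+CR^\beta\|Ly\|^2_{2B}.
\]
Iterate this $k$ times, and apply~\eqref{eq-Cac} once more between $\frac32B$ and $2B$.
\end{proof}

Multiplication by a cutoff does not preserve $\dom L$. The next lemma is a substitute for a partition of unity.

\begin{lemma}\label{lem-partition}
Let $Z\subset X$ be a maximal $r$-separated set. Every $w\in\dom L$ can be written $w=\sum_{z\in Z}G_z$, with convergence in the graph norm, where $G_z\in\dom L$ is supported in $B(z,4r)$ and $\sum_z[G_z]_r^2\le C[w]_r^2$.
\end{lemma}

\begin{proof}
We first show that for each $\eps_0>0$ there is $m\ge1$ with the following property, where $v_0=mr^{-\beta}$. If $g\in L^2(X\setminus X_0)$ vanishes outside $B(z,r)$, then there is $G\in\dom L$, vanishing outside $B(z,3r)$, with
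\begin{equation}\label{eq-parametrix}
 \|(L+v_0)G-g\|\le\eps_0\|g\|.
\end{equation}
Let $B_j=B(z,(3-2^{1-j})r)$ and $v_j=2^{j\beta}v_0$. Given $J\ge1$, define a potential $V$ to be $v_0$ on $B_1$, $v_j$ on $B_{j+1}\setminus B_j$ for $j<J$, and $v_J$ outside $B_J$. Put
\[
 y=(L+V)^{-1}g,\qquad E_j=\nu_y(X\setminus B_j)+\int_{X\setminus B_j}V|y|^2\,d\mu.
\]
Testing the equation with $y$ gives $E_0\le(\lambda v_0)^{-1}\|g\|^2$. For $j<J$ apply~\eqref{eq-test} with $\eta=1-\chi$ on the annulus $B_{j+1}\setminus B_j$, which has width $2^{-j}r$. Since $\eta g=0$, we get
\[
 \tfrac\lambda2E_{j+1}\le(\eps+C_\eps/m)E_j.
\]
Choosing first $\eps$ and then $m$, we can arrange that $E_{j+1}\le\vartheta E_j$ with $\vartheta$ as small as we wish. Then
\[
 \|(L+v_0)y-g\|^2=\|(V-v_0)y\|^2\le\sum_{j=1}^Jv_jE_j
 \le\lambda^{-1}\|g\|^2\sum_{j\ge1}(2^\beta\vartheta)^j\le\eps_0^2\|g\|^2.
\]
Also $\|y\|^2_{X\setminus B(z,3r)}\le E_J/v_J\to0$ as $J\to\infty$. A weak limit point of these functions $y$ in the graph norm satisfies~\eqref{eq-parametrix}.

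Now split $g=(L+v_0)w$ into pieces carried by disjoint subsets of the balls $B(z,r)$, and apply~\eqref{eq-parametrix} to each piece. The errors are supported in the balls $B(z,4r)$, whose overlap is bounded by A1. For a suitable fixed $\eps_0$ their sum has norm at most $\frac12\|g\|$. Repeat the construction on the remainder and sum the resulting geometric series. This gives functions $G_z$ with $\sum(L+v_0)G_z=g$ and $\sum\|(L+v_0)G_z\|^2\le C\|g\|^2$. The lemma follows because $[G]_r\asymp r^{\beta/2}\|(L+v_0)G\|$ for accretive $L$.
\end{proof}

\subsection*{Cells}
We use a finite version of Christ's construction~\cite{Chr}. Fix a power $\delta$ of $\frac12$ with $8\kappa\delta\le\frac1{20}$. Let $\ell_n=\ell_0\delta^n$, and for $0\le n\le n_1$ let $Z_n$ be any maximal $\ell_n$-separated subset of $X$. Assign each point of $X$, in a Borel way, to a nearest point of $Z_{n_1}$. Assign each point of $Z_{n+1}$ to a nearest point of $Z_n$.

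An \emph{$n$-cell} $Q$ consists of the points that are led by these assignments to a given $z_Q\in Z_n$. Cells of different levels count as different. For an $n$-cell write
\[
 \ell_Q=\ell_n,\qquad s_Q=s_n=\ell_n^\beta,\qquad B_Q=B(z_Q,8\kappa\ell_n).
\]
The $n$-cells partition $X$, and summing a geometric series shows that
\begin{equation}\label{eq-cells}
 B(z_Q,\ell_Q/3)\subset Q\subset B(z_Q,2\ell_Q).
\end{equation}
Hence $B_R\subset B(z_Q,3\ell_Q)$ whenever $R\subsetneq Q$. By A1 each cell has boundedly many children, and the balls $B_Q$ of one level have bounded overlap. Let $\T$ be the tree formed by one $0$-cell and its descendants. No constant below depends on these choices.

For $v\in\F$ put $\Lambda_Qv=\chi\cdot(v-v_{B(z_Q,4\ell_Q)})$, where $\chi$ is the cutoff of A3 between $B(z_Q,3\ell_Q)$ and $B(z_Q,4\ell_Q)$. By A2 and A3,
\begin{equation}\label{eq-loc}
 \E(\Lambda_Qv)\le C\nu_v(\tfrac12B_Q),\qquad
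 \Lambda_Qv-v\text{ is constant on }B_R\text{ for }R\subsetneq Q.
\end{equation}
For any $g_i\in L^2$, bounded overlap and Young's convolution inequality give
\begin{equation}\label{eq-Hardy}
 \sum_n\ \sum_{n\text{-cells }Q}s_n^{-1}\Bigl\|\sum_{i\ge n}g_i\Bigr\|^2_{B_Q}\le C\sum_is_i^{-1}\|g_i\|^2.
\end{equation}

\subsection*{Approximation by spaces of bounded dimension}
This subsection concerns only the symmetric form $\E$, and $[\,\cdot\,]_r$ refers here to $-\Delta$.

\begin{proposition}\label{prop-FD}
There are subspaces $Y_Q\subset L^2(B_Q)$, containing the constants and of dimension at most $C$, such that the quantities
\[
 \tau_Q(u)=s_Q^{-1}\min_{h\in Y_Q}\|u-h\|^2_{B_Q}
\]
satisfy $\sum_{Q\in\T}\tau_Q(u)\le C\E(u)$ for all $u\in\F$.
\end{proposition}

Put $u^{(n)}=(1-s_n\Delta)^{-1}u$, so that $s_n\Delta u^{(n)}=u^{(n)}-u$. The spectral theorem gives
\begin{equation}\label{eq-spectral}
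 \sum_n\Bigl(s_n^{-1}\|u-u^{(n)}\|^2+[u^{(n+1)}-u^{(n)}]_{\ell_n}^2\Bigr)\le C\E(u).
\end{equation}

\begin{proof}[Proof under {\rm(FR)}]
If $2\kappa B_Q=X$, let $Y_Q$ be the constants. There are boundedly many such cells at each level, and they satisfy $\diam X\le C\ell_Q$. By A2, $\tau_Q(u)\le C(\diam X/\ell_Q)^\beta\E(u)$, which is summable.

Let $Q$ be any other $n$-cell. Take $U$ as in (FR), with $B_Q\subset U\subset\kappa B_Q$, and let $\F_U$ be the space of functions in $\F$ that vanish outside $U$. Since $X$ is connected, $3\kappa B_Q\setminus\kappa B_Q$ contains a ball of the same radius as $\kappa B_Q$. So A1 and A2 give $\|v\|^2\le Cs_n\E(v)$ on $\F_U$.

Let $Y_Q$ be spanned by the constants and the restrictions to $B_Q$ of those $h\in\F$ that are $\E$-orthogonal to $\F_U$. If such an $h$ vanishes on the boundary of $U$, then $\one_Uh\in\F_U$ and $\E(\one_Uh)=\E(h,\one_Uh)=0$, so $h=0$ on $U$. Hence $\dim Y_Q\le C$.

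Write $u^{(n)}=h+v$, where $v$ is the $\E$-orthogonal projection on $\F_U$. Then
\[
 \|v\|^2\le Cs_n\E(u^{(n)},v)\le C\|u-u^{(n)}\|_U\|v\|.
\]
Thus $\tau_Q(u)\le Cs_n^{-1}\|u-u^{(n)}\|^2_{\kappa B_Q}$, and~\eqref{eq-spectral} completes the proof.
\end{proof}

For the rest of this subsection assume (G), so that $s_Q=\ell_Q^2$. The harmonic functions on a ball may now form an infinite dimensional space, and we shall find $Y_Q$ by duality. Denote the parent of $Q$ by $\hat Q$, and put
\[
 o_Q(u)=\ell_Q^{-2}\|u-u_{B_Q}\|_{B_Q}^2.
\]
For vector valued functions, all quadratic expressions are summed over the components.

\begin{lemma}\label{lem-max}
For every family of pairwise disjoint cells $R\in\T$ other than the root, $\sum_Ro_{\hat R}(w)\le C\E(w)$ for all $w\in\F$.
\end{lemma}

\begin{proof}
By A2 and (G), Lipschitz functions satisfy a $(1,2)$-Poincar\'e inequality with gradient $\Lip w$. The theorem of Keith and Zhong~\cite{KZ} states that on a complete doubling metric measure space this implies a $(1,p)$-Poincar\'e inequality for some $p<2$. For $p$ close enough to $2$, the Sobolev--Poincar\'e theorem~\cite[Theorem 5.1]{HK} raises the exponent on the left to $2$. That is, for a ball $B$ of radius $r$,
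\[
 \mu(B)^{-1}\|w-w_B\|_B^2\le Cr^2\bigl(((\Lip w)^p)_{CB}\bigr)^{2/p}.
\]
Let $\mathcal M$ be the uncentered maximal operator. Since $\mu(B_{\hat R})\le C\mu(R)$, we get
\[
 \sum_Ro_{\hat R}(w)\le C\sum_R\int_R\bigl(\mathcal M((\Lip w)^p)\bigr)^{2/p}d\mu\le C\|\Lip w\|^2.
\]
For general $w\in\F$ apply this to $w_\rho=\sum_zw_{B(z,\rho)}\varphi_z$. Here $z$ runs over a maximal $\rho$-separated set, and $\{\varphi_z\}$ is a $C/\rho$-Lipschitz partition of unity subordinate to the balls $B(z,2\rho)$. By A2, $\|\Lip w_\rho\|^2\le C\E(w)$, and $w_\rho\to w$ in $L^2$ as $\rho\to0$.
\end{proof}

Fix $u=(u_1,\dots,u_m)\in\F^m$. Let $\gamma_1(Q)\ge\gamma_2(Q)\ge\cdots$ be the eigenvalues of the form $\alpha\mapsto o_Q(\alpha\cdot u)$ on $\mathbb C^m$, followed by zeros. Put
\[
 t_k(Q)=\sum_{j>k}\gamma_j(Q)=\min_\pi o_Q(\pi u),
\]
where $\pi$ runs over the orthogonal projections in $\mathbb C^m$ with kernel of dimension at most $k$.

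\begin{lemma}\label{lem-tail}
There is an integer $N\le C$, independent of $m$ and $u$, such that $\sum_{Q\in\T}t_N(Q)\le C\E(u)$.
\end{lemma}

\begin{proof}
For $0\le i\le n_1$, use Lemma~\ref{lem-partition} to write $u^{(i+1)}-u^{(i)}=\sum_{z\in Z_i}G_{i,z}$. For an $n$-cell $Q$ let $I_Q$ be the set of pairs $(n,z)$, $z\in Z_n$, such that $B(z,4\ell_n)$ meets $B_Q$. Define
\[
 b_Q=\ell_n^{-2}\|u-u^{(n)}\|^2_{B_Q}
 +\ell_n^{-2}\Bigl\|\sum_{i\ge n}\sum_z|G_{i,z}|\Bigr\|_{B_Q}^2
 +\sum_{(n,z)\in I_Q}[G_{n,z}]_{\ell_n}^2.
\]
By~\eqref{eq-Hardy}, \eqref{eq-spectral} and bounded overlap, $\sum_Qb_Q\le C\E(u)$.

\smallskip
\emph{Cells where some $t_k$ drops sharply.} Let $\Stop_k$ consist of the root and all $Q$ with $t_k(Q)\le\eps t_k(\hat Q)$. We claim that for a suitable $\eps>0$, independent of $k$,
\begin{equation}\label{eq-drops}
 \sum_{Q\in\Stop_k}t_k(Q)\le C\E(u).
\end{equation}
Fix an $n$-cell $Q\in\Stop_k$, and choose $\pi$ with $o_Q(\pi u)=t_k(Q)$. Let $\T_Q$ be the set of cells $P$ for which $Q$ is the first member of $\Stop_k$ on the path from $P$ to the root. The sets $\T_Q$ partition $\T$. Put
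\[
 w=\Lambda_Q\pi u^{(n)}+\sum_{(i,z)\in I}\pi G_{i,z},\qquad I=\bigcup_{P\in\T_Q}I_P.
\]
Estimate the first term by~\eqref{eq-loc} and~\eqref{eq-Cac}, and the sum by~\eqref{eq-sym}. This gives
\[
 \E(w)\le Ct_k(Q)+C\sum_{P\in\T_Q}b_P.
\]
Let $P\in\T_Q$ have level $n'>n$. Its ancestors up to $Q$ lie in $\T_Q$, and their balls contain $B_P$. So every $G_{i,z}$ with $n\le i<n'$ that does not vanish on $B_P$ occurs in $w$. On $B_P$, therefore, $w-\pi u^{(n')}$ is a constant plus some of the $\pi G_{i,z}$ with $i\ge n'$. It follows that $o_P(\pi u)\le Co_P(w)+Cb_P$.

The cells $R\in\Stop_k$ with $\hat R\in\T_Q$ are pairwise disjoint, and boundedly many of them have $\hat R=Q$. Summing over them and using Lemma~\ref{lem-max},
\[
 \sum_Rt_k(R)\le\eps\sum_Ro_{\hat R}(\pi u)\le C\eps\Bigl(t_k(Q)+\sum_{P\in\T_Q}b_P\Bigr).
\]
Fix $\eps$ so that $C\eps\le\frac12$, and sum over $Q\in\Stop_k$. Since $t_k\le C\E(u)$ at the root by A2, we obtain~\eqref{eq-drops}.

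\smallskip
\emph{The remaining cells.} It is now enough to find $N$ such that $t_N(Q)\le Cb_{\hat Q}$ whenever $Q\notin\bigcup_{k<N}\Stop_k$. Write $g(\alpha)=o_Q(\alpha\cdot u)$ and $\hat g(\alpha)=o_{\hat Q}(\alpha\cdot u)$, with eigenvalues $\gamma_j$ and $\hat\gamma_j$. Since $B_Q\subset B_{\hat Q}$, we have $g\le C_0\hat g$ with $C_0=\delta^{-2}$.

Let $n$ be the level of $\hat Q$. By A2 and~\eqref{eq-loc}, $o_Q(v)\le C\nu_v(\frac12B_{\hat Q})$. Apply Lemma~\ref{lem-compact} to $v=\alpha\cdot u^{(n)}$ on $\frac12B_{\hat Q}$, with $a=v_{B_{\hat Q}}$. We find that for each $\eta\in(0,1)$ there is an integer $J(\eta)\geq1$ such that
\begin{equation}\label{eq-eta}
 g\le\eta\hat g+h\quad\text{on a subspace of codimension at most }J(\eta).
\end{equation}
Here $h(\alpha)=C\ell_n^{-2}\|\alpha\cdot(u-u^{(n)})\|^2_{B_{\hat Q}}$ does not depend on $\eta$, and its trace is at most $b=Cb_{\hat Q}$.

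Intersect the subspace in~\eqref{eq-eta} with the orthogonal complement of the first $k$ eigenvectors of $\hat g$, and take traces. This gives $t_{k+J(\eta)}(Q)\le\eta t_k(\hat Q)+b$. For $k<N$ we have $t_k(\hat Q)<t_k(Q)/\eps$, so the choice $\eta=\eps/2$ yields
\begin{equation}\label{eq-tailtop}
 t_k(Q)\le2J(\eps/2)\gamma_{k+1}+2b\qquad(k<N).
\end{equation}
In particular $\hat\gamma_j\le t_{j-1}(\hat Q)\le C_1(\gamma_j+b)$ for $j\le N$, with $C_1$ independent of $N$.

Now fix $\eta$ with $C_0\eta(2C_1+1)^2<1$, and let $N=2J(\eta)$. Suppose that $\gamma_N>b/\eta$. On the span of the first $N$ eigenvectors of $g$, compare $g$ with $g'=\hat g+(b/\eta)|\alpha|^2$. We have $g\le C_0g'$ on this space, and $g\le\eta g'$ on a subspace of half its dimension. Taking determinants and using eigenvalue interlacing,
\[
 \prod_{j\le N}\gamma_j\le(C_0\eta)^{N/2}\prod_{j\le N}(\hat\gamma_j+b/\eta)
 \le\bigl(C_0\eta(2C_1+1)^2\bigr)^{N/2}\prod_{j\le N}\gamma_j.
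\]
This is impossible. So $\gamma_N\le b/\eta$, and~\eqref{eq-tailtop} with $k=N-1$ gives $t_N(Q)\le Cb$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-FD} under {\rm(G)}]
Let $N$ and $C$ be as in Lemma~\ref{lem-tail}. Let $\mathcal K$ be the set of families $\Pi=(\Pi_Q)_{Q\in\T}$, where $\Pi_Q$ is an operator on $L^2(B_Q)$ with $0\le\Pi_Q\le I$ and trace at most $N$. This set is convex, and compact in the weak operator topology. For scalar $u\in\F$ define a continuous affine function on $\mathcal K$ by
\[
 \Phi_u(\Pi)=\sum_Q\ell_Q^{-2}\bigl\langle(I-\Pi_Q)(u-u_{B_Q}),u-u_{B_Q}\bigr\rangle_{L^2(B_Q)}-C\E(u).
\]
Given $u=(u_1,\dots,u_m)$, let $\Pi_Q$ project on the first $N$ left singular vectors of the map $\alpha\mapsto\alpha\cdot(u-u_{B_Q})$. Lemma~\ref{lem-tail} says that $\sum_i\Phi_{u_i}(\Pi)\le0$.

Since $t\Phi_u=\Phi_{\sqrt tu}$, every convex combination of the functions $\Phi_u$ is non-positive somewhere on $\mathcal K$. By separation of convex sets in $\mathbb R^m$, any finitely many of them are non-positive at a common point. By compactness, all of them are non-positive at some $\Pi$. Let $Y_Q$ be spanned by the constants and the eigenvectors of $\Pi_Q$ with eigenvalue greater than $\frac12$. Then $\dim Y_Q\le2N+1$ and $\sum_Q\tau_Q(u)\le2C\E(u)$.
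\end{proof}

\subsection*{Almost orthogonality}
We now return to the operator $L$.

\begin{proof}[Proof of Proposition~\ref{prop-Bessel}]
Decompose each $w_n$ by Lemma~\ref{lem-partition} with $r=2^{-n}$. By convergence in the graph norm it suffices to treat finitely many of the pieces. Divide them into boundedly many classes, so that within a class all ratios of scales are powers of $\delta$, and the centers at scale $r$ are $24r$-separated. This is possible by A1. For one class, take the numbers $24r$ as scales $\ell_n$, enlarge the sets of centers to maximal separated sets $Z_n$, and form the cells. By~\eqref{eq-cells}, pieces belonging to different $0$-cells have disjoint supports.

After normalizing, we are reduced to the following situation. For each $Q\in\T$ we have $G_Q\in\dom L$, possibly zero, supported in $B(z_Q,\ell_Q/6)$ and with $[G_Q]_{\ell_Q}\le1$. We must show that $u_c=\sum_Qc_QG_Q$ satisfies $\E(u_c)\le C|c|^2$.

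Define
\[
 y_Q(c)=\sum_{R\supsetneq Q}c_RG_R,\qquad
 p_Q(c)=\sum_{R\supsetneq Q}(s_Q/s_R)^{1/2}\,s_R\|LG_R\|_{B_Q}^2\,|c_R|^2.
\]
Bounded overlap gives $\sum_Qp_Q(c)\le C|c|^2$. If $c$ vanishes at the $j\ge0$ nearest strict ancestors of $Q$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-source}
 s_Q\|Ly_Q(c)\|^2_{B_Q}\le C\delta^{j\beta/2}p_Q(c).
\end{equation}
If $R$ has a lower level than $Q$ and is not its ancestor, then $G_R=0$ on $B_Q$, by~\eqref{eq-cells} and the choice of $\delta$. So on $B_Q$ the difference $u_c-y_Q(c)$ is the sum of the terms whose level is at least that of $Q$. Proposition~\ref{prop-FD} and~\eqref{eq-Hardy} now give
\begin{equation}\label{eq-free}
 \sum_Q\bigl(\tau_Q(y_Q(c))+p_Q(c)\bigr)\le C\E(u_c)+C|c|^2.
\end{equation}

Let $q_Q(c)=\tau_Q(y_Q(c))+p_Q(c)$, and add $\nu_{u_c}(Q)$ to it when $Q$ is a leaf. This form depends only on the $c_R$ with $R\supseteq Q$, and
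\[
 N_Q(c)=\nu_{u_c}(Q)+\sum_{R\subseteq Q}\bigl(|c_R|^2+\tau_R(y_R(c))+p_R(c)\bigr).
\]
Since $\E(u_c)\le\sum_Qq_Q(c)$, it remains to verify the hypotheses of Theorem~\ref{thm-tree}.

\smallskip
(i) This follows from~\eqref{eq-free} and $\E(G_Q)\le\lambda^{-1}$.

\smallskip
(ii) Let $x\in\Past_Q$ and $f\in\Fut_Q$. For $R\subseteq Q$ we have $y_R(x)=u_x$. We also have $p_R(x)\le p_R(x+f)$, because $p_R$ is diagonal. Using $\|G_R\|\le s_R^{1/2}$ and~\eqref{eq-source} with $j=0$,
\[
 |\langle Lu_x,u_f\rangle|\le\sum_{R\subseteq Q}|f_R|\,s_R^{1/2}\|Lu_x\|_{B_R}
 \le C\sum_{R\subseteq Q}|f_R|\,p_R(x)^{1/2}\le CN_Q(x+f).
\]
Since $\partial u_f=\one_Q\partial u_f$, ellipticity gives
\[
 \lambda\E(u_f)\le|\E_A(u_{x+f},u_f)|+|\langle Lu_x,u_f\rangle|
 \le\lambda^{-1}\nu_{u_{x+f}}(Q)^{1/2}\E(u_f)^{1/2}+CN_Q(x+f).
\]
Hence $\E(u_f)\le CN_Q(x+f)$. By~\eqref{eq-free}, $N_Q(f)\le CN_Q(x+f)$. The triangle inequality now gives $N_Q(x)\le CN_Q(x+f)$, that is, $W_Q\le CK_Q$.

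\smallskip
(iii) Let $x\in\Past_Q$. Adding an element of $\Fut_Q$ to $x$ does not change $\tau_Q(y_Q(x))$ and does not decrease any $p_R(x)$. So $K_Q(x)\ge\tau_Q(u_x)+\sum_{R\subseteq Q}p_R(x)$, and
\[
 M_Q(x)\le\nu_{u_x}(Q)+\sum_{R\subsetneq Q}\tau_R(u_x)\le C\nu_{u_x}(\tfrac12B_Q).
\]
The last step is Proposition~\ref{prop-FD} applied to $\Lambda_Qu_x$, together with~\eqref{eq-loc}.

Given $j\ge1$, impose the following linear conditions on $x$, of which there are at most $Cj$. Let $u_x$ have mean zero on the balls that Lemma~\ref{lem-compact} provides for $\frac12B_Q$. Let $u_x$ be orthogonal to $Y_Q$ in $L^2(B_Q)$. Let $x$ vanish at the $j$ nearest strict ancestors of $Q$. Then Lemma~\ref{lem-compact} and~\eqref{eq-source} give
\[
 M_Q(x)\le Cj^{-4}\tau_Q(u_x)+C\delta^{j\beta/2}p_Q(x)\le Cj^{-4}W_Q(x).
\]
Therefore $\sigma_j(W_Q,M_Q)\le Cj^{-2}$ for all $j$, which is summable. This proves the proposition, and with it Theorem~\ref{thm-main}.
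\end{proof}

\begin{remark}\label{rem-carpet}
Assumption A4 was used only to prove Proposition~\ref{prop-FD}, which involves neither $A$ nor $X_0$. So Theorem~\ref{thm-main} holds on every space that satisfies A1--A3 and the conclusion of that proposition. The Sierpi\'nski carpet satisfies A1--A3, but we do not know whether Proposition~\ref{prop-FD} is true for it.
\end{remark}

\end{document}
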